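\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\bV}{\mathbf V}
\DeclareMathOperator{\cp}{cap}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\begin{document}
\title[Level-set percolation and the multiplicative coalescent]{Critical level-set percolation on finite graphs and the multiplicative coalescent}
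\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the scaling limit of the critical cluster volumes for level-sets of the zero-average Gaussian free field on finite metric graphs. Goswami and Pal showed that on a bounded-degree expander with $n$ vertices the largest cluster has order $n^{2/3}$ in a window of width $n^{-1/3}$. We prove that the whole sequence of rescaled volumes converges in $\ell^2$, jointly at any finite number of levels in the window, to Aldous's standard multiplicative coalescent. Uniform expansion is not needed: a spectral gap much larger than $n^{-1/3}$ and a bounded triangle diagram for the Green function suffice, and the exponent $1/3$ cannot be increased. The theorem covers all bounded-degree expanders, regular expanders of any degree, hypercubes, and tori of dimension at least $7$. Its conclusion fails on tori of dimensions $3$, $4$ and $5$. The main step is a law of large numbers making the capacity of a large cluster a deterministic multiple of its volume. It requires no symmetry and no local limit of the graphs.
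\end{abstract}
\maketitle

\section{Introduction}
\subsection{Background and motivation}
Aldous \cite{Al} showed that the component sizes of the critical Erd\H{o}s--R\'enyi graph converge to the excursion lengths of a Brownian motion with parabolic drift, and that they evolve through the critical window as a multiplicative coalescent. Such limits are much harder to obtain on graphs with a nontrivial geometry. For Bernoulli percolation, the Erd\H{o}s--R\'enyi limit was established on the hypercube by Blanc-Renaudie, Broutin and Nachmias \cite{BBN}, and on high-dimensional tori by Blanc-Renaudie and Nachmias \cite{BN}.

Level-sets of the zero-average Gaussian free field form a dependent percolation model on any finite graph. Their off-critical phases on locally tree-like regular graphs were studied in \cite{AC,Ce,CK}. Goswami and Pal \cite{GP1} considered the version on the metric graph, in the sense of Lupu \cite{Lu}. For all bounded-degree expanders on $n$ vertices they proved that, at levels $h=O(n^{-1/3})$, the largest cluster has between $\delta n^{2/3}$ and $\delta^{-1}n^{2/3}$ vertices with probability $1-O(\delta^{1/5})$. In the sequel \cite{GP2} they showed that at a fixed negative level the second largest cluster is at most logarithmic.

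Membership of the model in the Erd\H{o}s--R\'enyi universality class is left conjectural in \cite{GP1}, and we know of no later result identifying the critical limit. Here we identify it for the cluster volumes, on a class of graphs considerably larger than that of \cite{GP1}.

\subsection{Main results}
Consider a connected graph on a set $V$ of $n$ vertices, with conductances $c_{xy}=c_{yx}$ that are positive on edges and zero elsewhere. Put
\[
d_x=\sum_yc_{xy},\quad m=\sum_xd_x,\quad \pi_x=\frac{d_x}m,\quad \pi(f)=\sum_x\pi_xf_x,\quad \langle f,f'\rangle=\sum_xd_xf_xf'_x,
\]
and $\cE(f)=\sum_{\{x,y\}}c_{xy}(f_x-f_y)^2=f^TLf$. Let $0=\lambda_0<\lambda_1\le\dots\le\lambda_{n-1}\le2$ be the eigenvalues of the normalized Laplacian $\mathrm{diag}(d)^{-1}L$, with eigenfunctions $e_k$ orthonormal for $\langle\cdot,\cdot\rangle$. The zero-average Gaussian free field $\varphi$ is the centered Gaussian field with covariance
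\[
g(x,y)=\sum_{k\ge1}\lambda_k^{-1}e_k(x)e_k(y).
\]
Replace each edge by an interval of length $1/c_{xy}$ and extend $\varphi$ to these intervals by independent standard Brownian bridges. Let $\bV^{\ge h}=(V^{\ge h}_i)_{i\ge1}$ list the numbers of vertices in the components of $\{\varphi\ge h\}$ in decreasing order, followed by zeros. Define $\bV^{\le h}$ likewise. For unit conductances this is the model of \cite{GP1}. (Vertices below level $h$ are counted there as singleton clusters, which does not affect the limit below.)

We consider sequences of graphs with $n\to\infty$ such that, for a fixed $D<\infty$,
\begin{gather}
1\le d_x\le D\quad\text{for all }x,\tag{D}\label{D}\\
\lambda_1n^{1/3}\to\infty,\tag{G}\label{G}\\
\sum_{y,z}d_yd_z\,g(x,y)g(y,z)g(z,x)=\sum_{k\ge1}\lambda_k^{-3}e_k(x)^2\le D\quad\text{for all }x.\tag{T}\label{T}
\end{gather}
Condition \eqref{T} is a random walk analogue of the triangle condition of \cite{AN}. Condition \eqref{D} does not bound the number of neighbors of a vertex.

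Let $W$ be a standard Brownian motion and $W^\ell(t)=W(t)+\ell t-t^2/2$. Let $\gamma(\ell)$ be the decreasing sequence of lengths of the excursions of $W^\ell$ above its running minimum. It is square summable \cite{Al}, and $(\gamma(\ell))_{\ell\in\R}$ is the standard multiplicative coalescent \cite[Corollary~3]{BM}.

\begin{theorem}[Scaling limit in the critical window]\label{thm:main}
Assume \eqref{D}, \eqref{G} and \eqref{T}, and put
\[
\beta_n=\frac1n\sum_x\big(2\pi g(x,x)\big)^{-1/2}\asymp1 .
\]
There is a deterministic sequence $\varepsilon_n\asymp n^{-1/3}$ with the following property. If $\ell_0>\dots>\ell_J$ and $h^j_n/\varepsilon_n\to-\ell_j$ for each $j$, then
\[
\frac1{\beta_nn\varepsilon_n}\Big(\bV^{\ge h_n^0},\dots,\bV^{\ge h_n^J},\ \bV^{\le h_n^0}\Big)\longrightarrow\big(\gamma(\ell_0),\dots,\gamma(\ell_J),\ \gamma'(-\ell_0)\big)
\]
in distribution in $(\ell^2)^{J+2}$, where $\gamma'$ is an independent copy of $\gamma$.
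\end{theorem}

The only quantity that is not explicit is $\varepsilon_n$. In particular, at level $0$ the ratio of the two largest volumes has the same limit law as in $G(n,1/n)$, with no normalization to choose.

\begin{corollary}[Examples]
The conclusion of Theorem~\ref{thm:main} holds for
\begin{enumerate}
\item all bounded-degree expanders, with unit conductances;
\item the tori $(\Z/M\Z)^k$ with $k\ge7$ fixed, with unit conductances;
\item regular expanders of any degree and hypercubes, with conductances $1/\mathrm{degree}$.
\end{enumerate}
\end{corollary}
\begin{proof}
The sum in \eqref{T} is at most $\lambda_1^{-3}$, which covers expanders. On a transitive graph it equals $m^{-1}\sum_{i\ge1}\lambda_i^{-3}$. On the torus this is bounded for $k>6$, and $\lambda_1\asymp n^{-2/k}$. On $\{0,1\}^k$ the eigenvalues are $2i/k$ with multiplicities $\binom ki$, so the sum tends to $1$ and $\lambda_1=2/k$.
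\end{proof}

Multiplying all conductances by a constant only rescales the levels, so the third item also describes the unweighted graphs. The next result shows that the power of $n$ in \eqref{G} is the right one.

\begin{proposition}[Failure below the threshold]\label{prop:sharp}
Assume \eqref{D}, $\max_xg(x,x)\le D$, $\max_x|e_1(x)|\le Dn^{-1/2}$, and $\lambda_1\le n^{-1/3-\epsilon}$ for some fixed $\epsilon>0$. Then the conclusion of Theorem~\ref{thm:main} is false.
\end{proposition}

This applies to tori of dimensions $3$, $4$ and $5$. It also applies to seven-dimensional tori with one side of length about $n^{1/6+\epsilon}$ and the other sides equal, for arbitrarily small $\epsilon$. The six-dimensional torus is covered by neither result.

\subsection{Proof outline}
\begin{itemize}
\item \textbf{Exploration in capacity time.} As in \cite{GP1}, and earlier in \cite{LW,DW}, exploring clusters produces a Brownian motion whose clock is the capacity. A parabolic drift appears if the capacity of the explored set is proportional to the mass of the field on it. The task is to prove this proportionality with a deterministic constant.

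\item \textbf{Sign symmetry.} After integrating over the level, the clusters above and below it carry independent fair signs \cite{Lu}. (See \cite{ALS} for another use of the resulting signed decomposition of the field.) Concentration of a signed sum over all clusters therefore gives information on each cluster. In this way the spectral gap shows that volume and mass are proportional.

\item \textbf{Concentration of capacity.} Capacity is not a sum of local terms. However, the signed capacity of the large clusters is increasing in the field, and its increments are dominated by those of a quantity already known to concentrate. An approximate FKG inequality transfers the concentration. This use of association is in the spirit of Newman \cite{Ne}.

\item \textbf{Identification of the limit.} We explore higher levels first, as in the Prim order of Broutin and Marckert \cite{BM}. The law of large numbers concerns only completed clusters. This is enough, because a Brownian motion with parabolic drift that falls below its starting point has a positive chance of never returning.
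\end{itemize}

Sections~\ref{sec:prelim}--\ref{sec:explore} set up the field, the capacity and the exploration. Section~\ref{sec:apriori} proves moment bounds, and Section~\ref{sec:lln} the law of large numbers. The main results are deduced in Section~\ref{sec:limit}.

\medskip
\noindent\emph{Notations and conventions.} Except in \S\ref{subsec:sharp} we assume \eqref{D}, \eqref{G}, \eqref{T} and take $n$ large. We put
\[
N=n^{1/3},\qquad \kappa=\sqrt{\lambda_1/N},\qquad\text{so that}\qquad \kappa N\to\infty,\quad \kappa/\lambda_1\to0 .
\]
Constants $c,C$ do not depend on $n$. A vector added to a matrix stands for the corresponding diagonal matrix, and $\infty\cdot0=0$. Random variables $Z_{n,\eta}$ are \emph{small as $\eta\to0$} if $\lim_{\eta\to0}\limsup_n\mathrm{Prob}(|Z_{n,\eta}|>\epsilon)=0$ for every $\epsilon>0$. We use the same phrase for other parameters.

\section{Preliminaries}\label{sec:prelim}
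\subsection{The Green function}
Since $\lambda_k\le2$, condition \eqref{T} gives $g(x,x)\le4D$. Also $g\ge\frac12(\mathrm{diag}(d)^{-1}-m^{-1}11^T)$ as quadratic forms. Hence the covariance matrix of $\varphi$ at one or two vertices has all its eigenvalues in $[c,C]$.

Write $\|f\|^2=\langle f,f\rangle$ and $\|f\|_*^2=\sum_{k\ge1}\lambda_k^{-1}\langle f,e_k\rangle^2$. If $\pi(f)=0$, then
\begin{equation}\label{eq:norms}
\lambda_1\|f\|^2\le\cE(f),\quad \|f\|^2\le2\|f\|_*^2,\quad |\langle f,f'\rangle|\le\|f\|_*\,\cE(f')^{1/2}\le\lambda_1^{-1}\cE(f)^{1/2}\cE(f')^{1/2}.
\end{equation}

\subsection{Sign clusters}
Let $\P_a$ be the law of $\psi=\varphi+a$, so that $\pi(\psi)=a$, and let $\mu=\int_\R\P_a\,da$. Under the infinite measure $\mu$, the vertex values have density proportional to $e^{-\cE(\psi)/2}$ on $\R^V$. A \emph{sign cluster} $\cC$ is a nonempty intersection of $V$ with a component of $\{\psi\ne0\}$. Its sign is $\sigma_\cC$, and $\cC_x$ is the sign cluster of $x$. Almost surely the positive clusters are the vertex sets of the components of $\{\psi\ge0\}$.

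Lupu \cite[Lemma~3.2]{Lu} proved that for the metric graph free field with killing, the signs are independent and fair given $|\psi|$. The measure $e^{-\|\psi\|^2/2}\mu$ is a multiple of the law of such a field, and the weight depends only on $|\psi|$. Hence
\begin{equation}\label{eq:signs}
\text{under $\mu$, given $|\psi|$, the signs $\sigma_\cC$ are independent and fair.}
\end{equation}

For $s\in[0,\infty]$ let $\psi_{xy}(s)$ be the value of $\psi$ on the edge $\{x,y\}$ at distance $1/c_{xy}-1/(c_{xy}+s)$ from $x$. The usual transformation of a bridge into a Brownian motion gives
\begin{equation}\label{eq:edge}
(c_{xy}+s)\,\psi_{xy}(s)=c_{xy}\psi_x+s\psi_y+W^{xy}_s,
\end{equation}
where $W^{xy}$ is a standard Brownian motion independent of $\psi|_V$ and of the bridges on the other edges. Let $R_{xy}\in(0,\infty]$ be the first zero of $\psi_{xy}$. Put $\rho(s)=s/(1+s)=\int_0^\infty(1-e^{-ts})e^{-t}dt$, with $\rho(\infty)=1$.

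The hitting time $\tau$ of $0$ by a Brownian motion with drift $b$ started at $z>0$ satisfies
\begin{equation}\label{eq:laplace}
\E e^{-t\tau}=\exp\big(-z(b+\sqrt{b^2+2t})\big),\qquad t>0.
\end{equation}
Integrating against $e^{-t}dt$, we find
\begin{equation}\label{eq:H}
\begin{gathered}
\E\big[\rho(R_{xy})\,\big|\,\psi|_V\big]=H\big(c_{xy}|\psi_x|,\ \sgn(\psi_x)\psi_y\big),\\
\text{where}\quad H(0,b)=0,\quad |\partial_zH(z,b)|\le2+2|b|,\quad |\partial_bH(z,b)|\le2z .
\end{gathered}
\end{equation}

Besides the volume $|\cC|$, we use two sizes of a cluster, both determined by $|\psi|$:
\[
w(\cC)=n\sum_{x\in\cC}\pi_x|\psi_x|,\qquad v(\cC)=\sum_{x\in\cC}\Big(1+\sum_{y\sim x}\rho(R_{xy})\Big).
\]
We call $w(\cC)$ the \emph{mass}. Note that $\sum_\cC\sigma_\cC w(\cC)=n\pi(\psi)$.

\section{Zero-average and massive capacities}\label{sec:cap}
We encode explored sets by vectors $r\in[0,\infty]^V$. Write
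\[
K(r)=\{y:r_y=\infty\},\quad U(r)=V\setminus K(r),\quad q(r)=\sum_y\rho(r_y),\quad \cE_r(f)=\cE(f)+\sum_yr_yf_y^2,
\]
and $\bar r_y=r_y+\sum_{x\in K(r)}c_{xy}$ for $y\in U(r)$. The vector $r(\cC)$ of a cluster equals $\infty$ on $\cC$ and $\sum_{x\in\cC,\,x\sim y}R_{xy}$ at $y\notin\cC$. Thus $q(r(\cC))\le v(\cC)$. We write $\cC$ for $r(\cC)$ in the arguments of the functions defined next.

For $r\ne0$ let $g_r$ be the inverse of the restriction of $L+r$ to $U(r)$, extended by zero. Its entries are nonnegative. Define
\[
\cp(r)=\min\{\cE_r(u):\pi(u)=1\}=(\pi^Tg_r\pi)^{-1},\qquad\text{with minimizer }u_r=\cp(r)\,g_r\pi .
\]
For a cluster this is the zero-average capacity of \cite{GP1}. With $\cp(0)=0$ and $\cp(r)=\infty$ when $U(r)=\emptyset$, it is continuous and strictly increasing in each coordinate.

Let $g_r^\kappa=g_{r+\kappa d}$, $\bar p_r=\kappa g^\kappa_rd$ and $p_r=1-\bar p_r$. The \emph{massive capacity} is
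\begin{equation}\label{eq:capk}
\cp_\kappa(r)=\min_f\big\{\cE_r(1-f)+\kappa\|f\|^2\big\}=\kappa\langle1,p_r\rangle,
\end{equation}
with minimizer $p_r$.

There is a probabilistic interpretation. Let $X$ be the walk with jump rates $c_{xy}$, killed at rate $\kappa d_x$ and started from the measure $\kappa d$. Its law $\mathsf Q$ is invariant under time reversal. Place Poisson \emph{$r$-marks} on the path at rate $r(X_t)$. Then $p_r(x)$ is the probability that the walk from $x$ receives a mark, and $\cp_\kappa(r)=\mathsf Q(\text{there is an $r$-mark})$. Using independent marks for $r$ and $r'$, we see that the \emph{interaction}
\[
I(r,r')=\cp_\kappa(r)+\cp_\kappa(r')-\cp_\kappa(r+r')=\mathsf Q(\text{marks of both kinds occur})
\]
is nonnegative, and is increasing and subadditive in each argument.

\begin{lemma}\label{lem:cap}
\begin{enumerate}
\item[(a)] We have $\cp_\kappa\le(1+\kappa/\lambda_1)\cp$ and $\cp\le\cp_\kappa\,(1-\cp_\kappa/(\kappa m))^{-2}$. In particular, if one of the two capacities is $O(N^2)$, they differ by $o(N^2)$.
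\item[(b)] If $r\le r'$, then $0\le\cp_\kappa(r')-\cp_\kappa(r)\le16D^2\,(q(r')-q(r))$.
\item[(c)] $I(r,r')\le C\sum_yp_r(y)\rho(r'_y)$.
\item[(d)] If $r\neq0$, $K(r)\cap K(r')=\emptyset$ and $\cp(r+r')=O(N^2)$, then
\[
\sum_{y\in U(r)}\bar r_y\,|u_r(y)-u_{r+r'}(y)|\le I(r,r')+o(N^2).
\]
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Use the test functions $f=1-u_r$ and $u=\bar p_r/\pi(\bar p_r)$. The two inequalities hold for any positive value of $\kappa$.

(b) Here and in (c) we may assume by continuity that the vectors are finite. The equation $r\bar p_r=(L+\kappa d)p_r$ gives $r_y\bar p_r(y)\le3D$, so
\begin{equation}\label{eq:esc}
\bar p_r(y)\le4D/(1+r_y).
\end{equation}
By \eqref{eq:capk}, $\partial\cp_\kappa/\partial r_y=\bar p_r(y)^2\le16D^2\rho'(r_y)$.

(c) By time reversal, $I(r,r')$ is at most twice the measure of paths with an $r$-mark after the first $r'$-mark. The first $r'$-mark is at $y$ with measure $r'_y\bar p_{r'}(y)$, which is at most $4D\rho(r'_y)$ by \eqref{eq:esc}. Apply the Markov property at that mark.

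(d) Write $t=\cp(r)$ and $U=U(r)$. On $U$ we have
\[
(L+\kappa d+r)(u_r-\bar p_r)=d\cdot\big(t/m-\kappa(1-u_r)\big),\qquad g_r^\kappa\bar r=p_r .
\]
Since $\|1-u_r\|^2\le t/\lambda_1$ and $\|p_r\|^2\le\cp_\kappa(r)/\kappa$, it follows that
\[
\sum_U\bar r\,|u_r-\bar p_r|\le\frac tm\langle1,p_r\rangle+\kappa\|1-u_r\|\,\|p_r\|\le\frac{Ct^2}{\kappa m}+Ct\sqrt{\kappa/\lambda_1}=o(N^2).
\]
The same holds for $r''=r+r'$. On $U(r'')$ we have $\bar r''=\bar r+\bar r'$, and off this set $u_{r''}=\bar p_{r''}=0$. As $\bar p_{r''}\le\bar p_r$, it remains to bound $\sum_U\bar r(\bar p_r-\bar p_{r''})$. Now
\[
\sum_U\bar r\,\bar p_r=\cp_\kappa(r)-\kappa\sum_{x\in K(r)}d_x .
\]
Applying this identity to $r''$ and $r'$, and using $\bar p_{r''}\le\bar p_{r'}$, we get
\[
\sum_U\bar r\,\bar p_{r''}\ge\sum_{U(r'')}\bar r''\bar p_{r''}-\sum_{U(r')}\bar r'\bar p_{r'}=\cp_\kappa(r'')-\cp_\kappa(r')-\kappa\sum_{x\in K(r)}d_x .
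\]
The difference of the two right-hand sides is $I(r,r')$.
\end{proof}

\section{Exploration of sign clusters}\label{sec:explore}
\subsection{Exploration process}
Fix thresholds $0=\delta_0<\dots<\delta_J$. A \emph{$j$-cluster} is a positive cluster of $\psi-\delta_j$; its quantities $w,v,r$ are computed from $\psi-\delta_j$. Let $z_1,z_2,\dots$ be independent uniform vertices, called \emph{roots}. Occasionally we prescribe $z_1$.

The exploration keeps a set $K$ of \emph{revealed} vertices, initially empty. On each edge from $x\in K$ to $y\notin K$ it keeps a \emph{tip}, with position $s_{xy}\in[0,\infty)$ and \emph{value} $\psi_{xy}(s_{xy})$. When a vertex is revealed, the tips pointing to it are discarded, and tips at position $0$ are created on its edges to unrevealed vertices. Each step is of one of three kinds, with ties broken by a fixed order.
\begin{enumerate}
\item If all tips have value $0$, take the first unrevealed root $y$. Observe $s\psi_y+W^y_s$ for $0\le s<\infty$, where $W^y$ is an auxiliary independent Brownian motion. This reveals $y$.
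\item If some tip has a negative value, advance it until its value is $0$ or it reaches the end of its edge. In the latter case that endpoint is revealed.
\item Otherwise let $j$ be maximal such that some tip has value greater than $\delta_j$. Advance such a tip until its value is $\delta_j$ or it reveals the end of its edge.
\end{enumerate}
We call these \emph{root}, \emph{negative} and \emph{positive} steps. There are finitely many steps.

The \emph{state} $r$ equals $\infty$ on $K$, and $r_y=\sum_{x\in K,\,x\sim y}s_{xy}$ for $y\notin K$. During a root step at $y$ we add the running parameter $s$ to $r_y$. We parametrize the exploration by $t=\cp(r)\in[0,\infty)$. The state and the revealed set at time $t$ are $r^t$ and $K_t$, and $(\cF_t)$ is the filtration generated by the roots and the observations. The sign clusters of the roots are explored one after another, and the first is finished at time $\cp(\cC_{z_1})$.

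Time $0$, and the end of any step after which all tip values lie in $[0,\delta_J]$, are called \emph{resting times}.

\begin{lemma}\label{lem:order}
Let $\cC$ be a $j$-cluster. Let $[s'_\cC,s_\cC]$ be the step revealing its first vertex, and let $t_\cC\ge s_\cC$ be the first end of a step at which all tip values are at most $\delta_j$. If $t_\cC<\infty$, then:
\begin{itemize}
\item at times $s'_\cC$ and $t_\cC$ all tip values lie in $[0,\delta_j]$;
\item $r^{t_\cC}=r^{s'_\cC}+r(\cC)$;
\item at time $t_\cC$ the tips issuing from $\cC$ have value $\delta_j$, and the other remaining tips have not moved since $s'_\cC$.
\end{itemize}
The same holds for a negative cluster, with $\delta_j$ replaced by $0$ and $t_\cC$ the time at which the cluster is finished.
\end{lemma}
\begin{proof}
At the end of a step, a tip of value greater than $\delta_j$ is joined to its base vertex inside $\{\psi>\delta_j\}$. While such a tip exists, the rule advances one of them and keeps it in $\{\psi\ge\delta_j\}$, so no new $j$-cluster is entered. When none exists, every edge leaving $K$ contains a point where $\psi\le\delta_j$, so every $j$-cluster meeting $K$ is contained in $K$. The assertions follow, and the negative case is the same.
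\end{proof}

\subsection{Exploration martingale}
For $y\notin K_t$ put
\[
\zeta_y=\sum_{x\in K_t,\,x\sim y}(c_{xy}+s_{xy})\psi_{xy}(s_{xy}),
\]
adding the running observation during a root step at $y$. With $r=r^t$, define $\hat\psi_t=\psi1_{K_t}+g_r\zeta$ and $Y_t=t\,\pi(\hat\psi_t)$, with $Y_0=0$. Since $\sum_{U(r)}\bar r\,u_r=t\sum_{U(r)}\pi_y$, we have for every $\delta\in\R$
\begin{equation}\label{eq:Y}
Y_t-\delta t=t\,\pi\big((\psi-\delta)1_{K_t}\big)+\sum_{y\notin K_t}u_r(y)(\zeta_y-\delta\bar r_y).
\end{equation}
At the end of a step, $\zeta_y-\delta\bar r_y=\sum_x(c_{xy}+s_{xy})(\psi_{xy}(s_{xy})-\delta)$. The process $Y$ is the martingale of \cite[Sections~4 and~6]{GP1}, written for our exploration.

\begin{lemma}\label{lem:mg}
Let $\tau$ be a positive finite stopping time and $r=r^\tau$.
\begin{enumerate}
\item[(a)] Under $\mu$, given $\cF_\tau$, the field $\psi|_V$ is Gaussian with mean $\hat\psi_\tau$ and covariance $g_r$. The unobserved parts of the edges are filled in by independent bridges.
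\item[(b)] Under $\P_a$ the conditional law is this Gaussian law conditioned on $\pi(\psi)=a$. Its mean is $M_\tau=\hat\psi_\tau+(a-Y_\tau/\tau)u_r$.
\item[(c)] On $\cF_t$ we have $d\P_a/d\P_0=\exp(aY_t-a^2t/2)$. Under $\P_a$, the process $B_t=Y_t-at$ is a standard $(\cF_t)$-Brownian motion.
\end{enumerate}
\end{lemma}
\begin{proof}
By \eqref{eq:edge}, each step observes a process $\xi(s)=s\psi_y+W_s$, with fresh Brownian noise, up to a stopping time. By Bayes' formula and Girsanov's theorem, stopping at $s<\infty$ multiplies the density of $\psi|_V$ by $\exp(\psi_y\xi(s)-s\psi_y^2/2)$. Running to $s=\infty$ conditions on $\psi_y$. So under $\mu$ the unrevealed values $f$ have density proportional to $\exp(-\frac12f^T(L+r)f+\zeta^Tf)$, and under $\P_a$ this density is restricted to $\pi(\psi)=a$. Together with the strong Markov property of the bridges, this proves (a) and (b).

In particular, $\pi(\psi)$ has conditional law $\mathcal N(Y_t/t,1/t)$ under $\mu$. Thus the likelihood of the observations under $\P_a$, as a function of $a$, is proportional to $\exp(aY_t-a^2t/2)$. This is therefore a $\P_0$-martingale for every $a$. The process $Y$ is continuous, also at the end of a revealing step, where $\xi(s)/s\to\psi_y$. Part (c) follows.
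\end{proof}

Take $z_1=z$. This vertex is revealed at time $t_0=1/g(z,z)\le C$, and $Y_{t_0}=t_0\psi_z$. By \eqref{eq:Y}, $Y$ keeps its sign until time $\cp(\cC_z)$. Hence \eqref{eq:laplace} gives, for any stopping time $\tau\in[t_0,\cp(\cC_z)]$,
\begin{equation}\label{eq:arm}
\P_a[\cp(\cC_z)>s\mid\cF_\tau]\le C|Y_\tau|\,(s^{-1/2}+|a|)\qquad\text{on }\{\tau\le s/2\}.
\end{equation}
Taking $\tau=t_0$ and integrating, we obtain for $s\ge1$
\begin{equation}\label{eq:capmean}
\E_a[\cp(\cC_z)\wedge s\mid\psi_z]\le C(1+|\psi_z|)(\sqrt s+|a|s).
\end{equation}

\section{Moment bounds for cluster volume}\label{sec:apriori}
On an expander, capacity is bounded below by a multiple of volume for every set. This is false under our hypotheses, but \eqref{T} gives such a bound on average. Write $\omega(\cC)=|\cC|+w(\cC)$.

\begin{proposition}\label{prop:apriori}
For $|a|\le\lambda_1$ and $C\le s\le n$,
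\[
\E_a\sum_\cC\Big[\omega(\cC)^21_{\{\cp(\cC)\le s\}}+s\,\omega(\cC)1_{\{\cp(\cC)>s\}}\Big]\le Cn\big(\sqrt s+|a|s+\lambda_1^{-1}\big).
\]
\end{proposition}

The summand dominates $\omega(\omega\wedge s)$. Taking $s=\eta N^2$ and using \eqref{G}, we get, uniformly in $|a|\le A/N$,
\begin{equation}\label{eq:small}
\limsup_nN^{-4}\,\E_a\sum_\cC\Big[\omega\,(\omega\wedge\eta N^2)+\omega^21_{\{\cp\le\eta N^2\}}\Big]\le C(\sqrt\eta+A\eta).
\end{equation}
For large $\eta$, the expected number of clusters with $\omega>\eta N^2$ is therefore at most $C(1+A)/\eta$. It follows that
\begin{equation}\label{eq:tight}
N^{-4}\sum_\cC\omega(\cC)^2\ \text{ is tight under }\P_a,\text{ uniformly in }|a|\le A/N .
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:apriori}]
Explore with $J=0$ and $z_1=z$, and condition on $\psi_z=b$. By symmetry assume $b>0$, and write $\E$ for the conditional expectation. Put $\tau=\cp(\cC_z)\wedge s$, $r=r^\tau$, $u=u_r$, and
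\[
\mathsf q=\E q(r),\qquad \mathsf w=n\,\E\pi(\psi1_{K_\tau}),\qquad \mathsf m=\E\|M_\tau-a\|_*^2 .
\]
These quantities are finite. We prove three inequalities between them.

\smallskip\noindent\emph{Step 1: $\mathsf m\le C(1+b^2+\mathsf q)$.} By Lemma~\ref{lem:mg}(b),
\[
\Var(\langle\psi,e_k\rangle\mid\cF_\tau)=\sup_{\pi(f)=0}\big\{2\langle f,e_k\rangle-\cE_r(f)\big\}.
\]
Let $\varrho_y=\rho(r_y)$ and $\chi=\varrho e_k-\pi(\varrho e_k)u$, and take $f=(e_k-\chi)/\lambda_k$. This gives
\begin{align*}
\lambda_k^2\big(\lambda_k^{-1}-\Var(\langle\psi,e_k\rangle\mid\cF_\tau)\big)&\le\cE(\chi)+\sum_yr_y(e_k-\chi)_y^2\\
&\le2\cE(\varrho e_k)+2\sum_yr_y(1-\varrho_y)^2e_k(y)^2+2\tau\,\pi(\varrho e_k)^2\\
&\le C\sum_y\varrho_ye_k(y)^2 .
\end{align*}
The last line uses $\cE(f)\le2\|f\|^2$, $r_y(1-\varrho_y)^2\le\varrho_y$, the Cauchy--Schwarz inequality and $\tau\le n$. Multiply by $\lambda_k^{-3}$ and sum over $k$. The variance decomposition and \eqref{T} yield $\mathsf m\le\|M_{t_0}-a\|_*^2+C\mathsf q$. Finally $M_{t_0}-a=(b-a)g(z,\cdot)/g(z,z)$, whose squared $*$-norm is at most $C(1+b^2)$ by \eqref{T}.

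\smallskip\noindent\emph{Step 2: $\mathsf q\le C(1+b^2+\mathsf w)$.} Call $y$ bad if $|M_t(y)-a|>\Gamma$ for some $t\in[t_0,\tau]$. By Doob's inequality and \eqref{eq:norms}, the expected number of bad vertices is at most $2\mathsf m/\Gamma^2$.

For any other $y\ne z$, we have $\rho(r_y)\le\sum_x\rho(R_{xy})$, the sum running over steps $x\to y$ that begin before $\tau$ at a time when $|M_t(y)-a|\le\Gamma$. At the beginning of such a step, $\psi_y$ has conditional variance at most $4D$. By \eqref{eq:H}, the conditional mean of $\rho(R_{xy})$ is then at most $C(1+\Gamma)c_{xy}\psi_x$. Summing over steps,
\[
\mathsf q\le1+2\mathsf m/\Gamma^2+C(1+\Gamma)\mathsf w .
\]
Use Step 1 and take $\Gamma$ to be a large constant.

\smallskip\noindent\emph{Step 3: $\mathsf w\le(2\mathsf m\,\E\tau)^{1/2}+C(b/\lambda_1+\E\tau)$.} Let $p$ be the function $p_r$ defined with $\lambda_1$ in place of $\kappa$. By Lemma~\ref{lem:cap}(a), $\cE(p)\le2\tau$ and $\langle1,p\rangle\le2\tau/\lambda_1$. We have $\hat\psi_\tau\ge0$, $p\ge0$, $p=1$ on $K_\tau$, and
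\[
\hat\psi_\tau=(M_\tau-a)+Y_\tau/\tau+(Y_\tau/\tau-a)(u-1).
\]
Hence, by $n\le m$ and \eqref{eq:norms},
\[
n\pi(\psi1_{K_\tau})\le\langle\hat\psi_\tau,p\rangle\le\sqrt{2\tau}\,\|M_\tau-a\|_*+(4Y_\tau+2|a|\tau)/\lambda_1 .
\]
Take expectations, using $\E Y_\tau=t_0b+a\E(\tau-t_0)$ and $|a|\le\lambda_1$.

\smallskip
The three steps give $\mathsf q+\mathsf w\le C(1+b^2+b/\lambda_1+\E\tau)$. Since $|K_\tau|\le q(r)$, \eqref{eq:capmean} yields
\[
\E\big[\omega(\cC_z)1_{\{\cp(\cC_z)\le s\}}+s1_{\{\cp(\cC_z)>s\}}\big]\le C(1+b^2)(\sqrt s+|a|s+\lambda_1^{-1}).
\]
Multiply by $1+n\pi_z|b|$, integrate over $b$ and sum over $z$.
\end{proof}

\section{Law of large numbers for large clusters}\label{sec:lln}
Let $\mu_A=\frac N{2A}\int_{-A/N}^{A/N}\P_a\,da$. The symbols $o_\mu$ and $O_\mu$ denote orders in probability under $\mu_A$, for every fixed $A$. Since $\mu$ is invariant under adding constants, any such statement about $\psi$ also holds for $\psi-\delta$ when $\delta=O(1/N)$. Put $\vartheta=2\beta_n\in[c,C]$.

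\begin{proposition}[Volume and mass]\label{prop:vol}
There is a bounded deterministic sequence $\theta=\theta_n$ such that
\[
\sum_\cC\big(|\cC|-\vartheta w(\cC)\big)^2+\sum_\cC\big(v(\cC)-\theta w(\cC)\big)^2=o_\mu(N^4).
\]
\end{proposition}

\begin{proposition}[Capacity and mass]\label{prop:cap}
Every subsequence of the graphs has a further subsequence along which, for some constant $\alpha\in(0,\infty)$,
\[
\max_\cC|\cp(\cC)-\alpha w(\cC)|=o_\mu(N^2),\qquad\max_{\cC\ne\cC'}I(\cC,\cC')=o_\mu(N^2).
\]
\end{proposition}

\subsection{Local observables}
The measures $\mu_A$ are not sign symmetric. To use \eqref{eq:signs}, we introduce the events
\[
\Omega_\Gamma=\Big\{\sum_\cC w(\cC)^2\le\Gamma N^4\Big\},
\]
which depend only on $|\psi|$. On $\Omega_\Gamma$, the variable $N\pi(\psi)$ has conditional second moment at most $\Gamma$ given $|\psi|$. By Chebyshev's inequality,
\[
N\mu(\Omega_\Gamma)\le2N\mu\big(|N\pi(\psi)|\le\sqrt{2\Gamma}\big)=4\sqrt{2\Gamma},
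\]
and the part of $\Omega_\Gamma$ where $|N\pi(\psi)|>A$ has relative measure at most $\Gamma/A^2$. Conversely, \eqref{eq:tight} says that $\limsup_n\mu_A(\Omega_\Gamma^c)\to0$ as $\Gamma\to\infty$. Therefore, for any events $E_n$,
\begin{equation}\label{eq:equiv}
\mu_A(E_n)\to0\text{ for all }A\quad\Longleftrightarrow\quad N\mu(E_n\cap\Omega_\Gamma)\to0\text{ for all }\Gamma,
\end{equation}
and likewise for iterated limits. If the numbers $b_\cC$ are determined by $|\psi|$ and the roots, the Chebyshev and Paley--Zygmund inequalities for Rademacher sums now give
\begin{equation}\label{eq:rade}
\sum_\cC\sigma_\cC b_\cC=o_\mu(1)\quad\Longleftrightarrow\quad\sum_\cC b_\cC^2=o_\mu(1),
\end{equation}
and likewise for smallness in a parameter.

\begin{proof}[Proof of Proposition~\ref{prop:vol}]
Let $Z_1=\sum_x\sgn\psi_x$ and $Z_2=\sum_x\sum_{y\sim x}\sgn(\psi_x)\rho(R_{xy})$. We claim that both have variance at most $Cn/\lambda_1=o(N^4)$ under $\P_a$, for $|a|\le1$.

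The correlation matrix of $\varphi|_V$ has norm at most $C/\lambda_1$. By Schur's inequality, so do all its positive entrywise powers. Expanding each $\sgn\psi_x$ in Hermite polynomials proves the claim for $Z_1$.

Given $\psi|_V$ the edges are independent, so $\E_a\Var(Z_2\mid\psi|_V)\le Cn$ by \eqref{eq:H}. Again by \eqref{eq:H}, the function $\E[Z_2\mid\psi|_V]$ is locally Lipschitz, and its derivative in $\psi_x$ is bounded by $C\sum_yc_{xy}(1+|\psi_y|)$. The Gaussian Poincar\'e inequality proves the claim for $Z_2$.

Both means vanish at $a=0$. After conditioning on $\psi|_V$, each summand depends on at most two vertex values, whose covariance matrix is uniformly nondegenerate. Differentiating their density shows that the first two derivatives of $a\mapsto\E_aZ_i$ are $O(n)$. Hence
\[
\E_aZ_1=\vartheta na+O(na^2),\qquad \E_a(Z_1+Z_2)=\theta na+O(na^2)
\]
with $\theta$ bounded. Since $na=\sum\sigma_\cC w(\cC)$, $Z_1=\sum\sigma_\cC|\cC|$ and $Z_1+Z_2=\sum\sigma_\cC v(\cC)$, the result follows from \eqref{eq:rade}.
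\end{proof}

\subsection{Capacity}
Call a cluster \emph{large} if $w(\cC)\ge N^2/\sqrt{\kappa N}$. Let $r^\pm$ be the sum of $r(\cC)$ over the large clusters of sign $\pm$, and put
\[
F(\psi)=\cp_\kappa(r^+)-\cp_\kappa(r^-).
\]
Proposition~\ref{prop:cap} rests on two lemmas.

\begin{lemma}[Concentration]\label{lem:conc}
Every subsequence has a further subsequence along which $N^{-2}F(\psi)=\Phi(N\pi(\psi))+o_\mu(1)$, for some nondecreasing function $\Phi:\R\to\R$.
\end{lemma}

\begin{lemma}[Weak interaction]\label{lem:inter}
Let $\mathcal I(\cC)=\sum_{\cC'\ne\cC}w(\cC')I(\cC,\cC')$. Under $\mu$, given the exploration of $\cC_z$ from $z_1=z$, the conditional mean of $\mathcal I(\cC_z)$ is at most $Cn/\kappa$.
\end{lemma}

We first deduce the proposition.

\begin{proof}[Proof of Proposition~\ref{prop:cap}]
Pass to a subsequence given by Lemma~\ref{lem:conc}. If $\lim_{b\to\infty}\Phi(b)/b$ exists in $(0,\infty)$, let $\alpha$ be this limit. Otherwise let $\alpha=1$.

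Call $\cC$ \emph{$\eta$-regular} if both $\mathsf x=\cp(\cC)/N^2$ and $\mathsf y=w(\cC)/N^2$ lie in $[\eta,1/\eta]$. By Lemma~\ref{lem:cap}(a,b), Proposition~\ref{prop:vol} and \eqref{eq:tight}, we have $\mathsf y=O_\mu(1)$ and $\mathsf x\le C\mathsf y+o_\mu(1)$, uniformly over clusters. By \eqref{eq:small}, the largest $\mathsf y$ among clusters with $\mathsf x\le\eta$ is small as $\eta\to0$. Thus the largest $\mathsf x+\mathsf y$ among irregular clusters is small as $\eta\to0$. Since $I(\cC,\cC')\le\cp_\kappa(\cC)\wedge\cp_\kappa(\cC')$, it suffices to prove both assertions for $\eta$-regular clusters, with $\eta$ fixed.

Let $\nu$ be the measure on pairs $(\psi,\cC)$ obtained from $N\mu$ by summing over $\eta$-regular clusters. It is invariant under flipping the sign of $\cC$. Write $\sum_\cC$ as $\sum_z|\cC_z|^{-1}$ and apply Lemma~\ref{lem:mg}(a). Given the exploration of $\cC$, the variable $\mathsf z=N\pi(\psi1_{V\setminus\cC})$ has law $\mathcal N(0,1/\mathsf x)$. By \eqref{eq:signs}, $N^{-4}\sum_{\cC'\ne\cC}w(\cC')^2$ then has conditional mean $1/\mathsf x\le1/\eta$.

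So the conditional probability of $\Omega_\Gamma$ tends to $1$ uniformly as $\Gamma\to\infty$. On $\Omega_\Gamma$ there are at most $\Gamma/\eta^2$ regular clusters. Hence $\nu$ has bounded total mass, and by \eqref{eq:equiv} every $o_\mu(1)$ quantity tends to zero in $\nu$-measure.

By Lemma~\ref{lem:inter}, $\int\mathcal I\,d\nu=O(N^4/(\kappa N))$. Therefore the total interaction of $\cC$ with the other large clusters is $o(N^2)$ in $\nu$-measure. Regular clusters are large, so this proves the second assertion.

Let $\psi^\pm$ be $\psi$ with the sign of $\cC$ set to $\pm$. By the bound just obtained and Lemma~\ref{lem:cap}(a), $F(\psi^+)-F(\psi^-)=2\cp(\cC)+o(N^2)$ in $\nu$-measure. Also $N\pi(\psi^\pm)=\mathsf z\pm\mathsf y$. Lemma~\ref{lem:conc} gives
\[
\Phi(\mathsf z+\mathsf y)-\Phi(\mathsf z-\mathsf y)-2\mathsf x\to0\quad\text{in $\nu$-measure}.
\]
Take any subsequential weak limit of the distribution of $(\mathsf x,\mathsf y,\mathsf z)$ under $\nu$. In the limit $\mathsf z$ is still $\mathcal N(0,1/\mathsf x)$ given $(\mathsf x,\mathsf y)$, and $\Phi$ has only countably many discontinuities. So for almost every $(\mathsf x,\mathsf y)$,
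\[
\Phi(b+\mathsf y)-\Phi(b-\mathsf y)=2\mathsf x\quad\text{for Lebesgue almost every }b .
\]
Iterating and using monotonicity, $\Phi(b)/b\to\mathsf x/\mathsf y$ as $b\to\infty$. Hence $\mathsf x=\alpha\mathsf y$ almost everywhere under every such limit, which proves the first assertion.
\end{proof}

The zero-average field is not positively associated. It becomes nearly so after adding a random constant much smaller than the window. Let $\Q_b$ be the law of $\varphi+b/N+\xi/\sqrt{\kappa m}$, where $\xi$ is an independent standard Gaussian variable. Note that $1/\sqrt{\kappa m}=o(1/N)$.

\begin{lemma}[Approximate FKG inequality]\label{lem:fkg}
If $f,f'$ are increasing measurable functions of the field with values in $[0,1]$, then $\Cov_{\Q_b}(f,f')\ge-\kappa/\lambda_1$.
\end{lemma}
\begin{proof}
Gaussian vectors with nonnegative covariances are associated \cite{Pi}, and by approximation so are the bridges. Conditioning on $\psi|_V$, we may thus assume that $f,f'$ depend only on the vertex values. After applying the Ornstein--Uhlenbeck semigroup we may assume that they are smooth.

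The covariance matrix is $\Sigma=\kappa^{-1}e_0e_0^T+g$. The matrix $\Sigma'=(L+\kappa d)^{-1}=\sum_{k\ge0}(\lambda_k+\kappa)^{-1}e_ke_k^T$ has nonnegative entries, and $0\le\Sigma-\Sigma'\le(\kappa/\lambda_1)\Sigma$ as quadratic forms. For a symmetric matrix $S$ put
\[
[f,f']_S=\int_0^1\E\big[\nabla f(\psi)^TS\,\nabla f'(\psi^{(s)})\big]\,ds,
\]
where $\psi^{(s)}$ is an $s$-correlated copy of $\psi$. The Gaussian interpolation formula states that $\Cov(f,f')=[f,f']_\Sigma$. The form $[\cdot,\cdot]_S$ is positive semidefinite whenever $S$ is, because the Ornstein--Uhlenbeck operators are. Now $[f,f']_{\Sigma'}\ge0$ by monotonicity, while Cauchy--Schwarz gives $|[f,f']_{\Sigma-\Sigma'}|\le(\kappa/\lambda_1)(\Var f\Var f')^{1/2}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:conc}]
Let $F_v=\sum_{\cC\text{ large}}\sigma_\cC v(\cC)$, and put $F_1=N^{-2}F$ and $F_2=N^{-2}(16D^2F_v-F)$. Both $F_1$ and $F_2$ are odd in $\psi$.

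They are also increasing. Indeed, when $\psi$ increases, the union of the large positive clusters grows, and so does $R_{xy}$ for each $x$ in it. Thus $r^+$ increases. By concavity of $\rho$, the increment of $q(r^+)$ is at most that of $\sum v(\cC)$ over large positive clusters. Apply Lemma~\ref{lem:cap}(b), and treat the negative clusters symmetrically.

By \eqref{eq:small} and Proposition~\ref{prop:vol}, the sum of $v(\cC)^2$ over clusters that are not large is $o_\mu(N^4)$. So \eqref{eq:rade} gives $F_v=\theta n\pi(\psi)+o_\mu(N^2)$. Moreover $\int\Q_b\,db=N\mu$, and $N\pi(\psi)\to b$ under $\Q_b$. After passing to a subsequence, there is therefore a constant $\theta'$ such that, for almost every $b$,
\begin{equation}\label{eq:sum}
F_1+F_2\to\theta'b\quad\text{in $\Q_b$-probability}.
\end{equation}

Let $m_i(b)$ be the midpoint of the interval of medians of $F_i$ under $\Q_b$. It is odd and nondecreasing in $b$. Fix $b$ satisfying \eqref{eq:sum}. By Lemma~\ref{lem:fkg}, each of the events $\{F_1\ge m_1,F_2\ge m_2\}$ and $\{F_1\le m_1,F_2\le m_2\}$ has probability at least $\frac14-o(1)$. Hence $m_1+m_2\to\theta'b$. By the same lemma, for $\epsilon>0$,
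\[
\tfrac12\Q_b[F_1\ge m_1+\epsilon]\le\Q_b[F_1+F_2\ge m_1+m_2+\epsilon]+\kappa/\lambda_1\to0 .
\]
The lower tail is the same, so $F_1-m_1(b)\to0$ in $\Q_b$-probability.

Since $m_1(b)$ and $m_2(b)$ have the same sign, they are bounded in $n$. By Helly's theorem, along a further subsequence $m_1\to\Phi$ almost everywhere, with $\Phi$ finite and nondecreasing. As $\Phi$ is continuous almost everywhere, $F_1-\Phi(N\pi(\psi))\to0$ in $\Q_b$-probability for almost every $b$. To finish, note that $\int_{-A-1}^{A+1}\Q_b\,db\ge A\mu_A$ for large $n$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:inter}]
Write $\cC=\cC_z$, $r=r(\cC)$ and $\chi=\psi1_{V\setminus\cC}$, and let $\E$ be the conditional expectation. We may assume $\cC\ne V$. By Lemma~\ref{lem:mg}(a), $\chi$ is centered Gaussian with covariance $g_r$. Also $g_r(x,x)\le\Var(\varphi_x-\varphi_z)\le C$.

Let $x\notin\cC$ and $y\sim x$. Given $\chi$ and the other edges, the mean of $\rho(R_{xy})$ is at most $c_{xy}|\chi_x|(2+2|\chi_y|)$. For $y\notin\cC$ this is \eqref{eq:H}. For $y\in\cC$, the unobserved part of the edge is a bridge from $\chi_x$ to $0$ of some length $l\le1/c_{xy}$. It has no zero within distance $l'<l$ of $x$ with probability
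\[
\P\big[|\mathcal N(0,1)|\le|\chi_x|(1/l'-1/l)^{1/2}\big].
\]
This increases with $l$, so \eqref{eq:H} with $\psi_y=0$ is an upper bound.

Fix $o\notin\cC$, and write $o\leftrightarrow x$ if $\cC_o=\cC_x$. On this event, either $o$ is connected to $x$ without the edge $\{x,y\}$, or $o$ is connected to $y$ without that edge and the edge contains no zero. The edge contains no zero with conditional probability at most $2c_{xy}|\chi_x\chi_y|$. Using $|t|\le1+t^2$, then \eqref{eq:signs}, and then Wick's formula, we get
\begin{align*}
\E\big[|\chi_o|1_{o\leftrightarrow x}\,\rho(R_{xy})\big]
&\le Cc_{xy}\,\E\big[|\chi_o\chi_x|(1+\chi_y^2)1_{o\leftrightarrow x}+|\chi_o\chi_y|(1+\chi_x^2)1_{o\leftrightarrow y}\big]\\
&=Cc_{xy}\,\E\big[\chi_o\chi_x(1+\chi_y^2)+\chi_o\chi_y(1+\chi_x^2)\big]\\
&\le Cc_{xy}\big(g_r(o,x)+g_r(o,y)\big).
\end{align*}

For every cluster $\cC'$ and every vertex $y$ we have $\rho(r_y(\cC'))\le1_{\cC'=\{y\}}+\sum_{x\in\cC',\,x\sim y}\rho(R_{xy})$. Thus, with $f=g_rd$,
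\[
\E\sum_{\cC'\ne\cC}w(\cC')\rho(r_y(\cC'))\le C+C\sum_xc_{xy}(f_x+f_y).
\]
Since $(L+\kappa d)p_r\ge0$, we have $\sum_yc_{xy}p_r(y)\le(1+\kappa)d_xp_r(x)$. So Lemma~\ref{lem:cap}(c) gives $\E\,\mathcal I(\cC)\le Cn+C\langle p_r,f\rangle$. By the resolvent identity,
\[
\langle p_r,f\rangle=d^T\big(g_r-\kappa g_r^\kappa\,\mathrm{diag}(d)\,g_r\big)d=d^Tg_r^\kappa d\le m/\kappa.\qedhere
\]
\end{proof}

\section{Scaling limit of cluster volumes}\label{sec:limit}
We work along a subsequence given by Proposition~\ref{prop:cap}, and run the exploration with $\delta_J=O(1/N)$.

For $\Lambda\ge1$, call a sign cluster \emph{selected} if it contains one of the first $\lfloor\Lambda N\rfloor$ roots. Its vertices and the $j$-clusters inside it are also called selected. Let $T_\Lambda$ be the time at which all selected clusters are finished. Given $\psi$, a sign cluster is selected with probability at most $\Lambda|\cC|/N^2$, and unselected with probability at most $\exp(-\Lambda|\cC|/(2N^2))$. By \eqref{eq:small} and \eqref{eq:tight}, uniformly under $\P_a$ with $a=O(1/N)$,
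\begin{equation}\label{eq:unsel}
N^{-4}\sum_{\cC\text{ unselected}}|\cC|^2\quad\text{is small as }\Lambda\to\infty .
\end{equation}

A \emph{block} is a $J$-cluster or a negative cluster. It is \emph{$\eta$-big} if it is selected and has at least $\eta N^2$ vertices. For fixed $\eta$, the number of $\eta$-big blocks is tight by \eqref{eq:tight}.

Let $1^\pm_t$ indicate that a positive, respectively negative, step is in progress. Put $A_t^\pm=\int_0^t1_s^\pm ds$ and
\[
X^j_t=\int_0^t1^+_s\,(dY_s-\delta_j\,ds)-\frac{(A^+_t)^2}{\alpha n},\qquad X^-_t=-\int_0^t1_s^-\,dY_s-\frac{(A_t^-)^2}{\alpha n}.
\]

\begin{proposition}\label{prop:expl}
Let $a_n=O(1/N)$. The following hold in probability under $\P_{a_n}$, with $\Lambda$ fixed unless stated otherwise.
\begin{enumerate}
\item[(a)] $T_\Lambda=O(N^2)$, and $N^2/T_\Lambda$ is small as $\Lambda\to\infty$.
\item[(b)] At time $T_\Lambda$ we have $A^++A^-=T_\Lambda+o(N^2)$ and $X^0-X^-=o(N)$.
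\item[(c)] Uniformly over selected $j$-clusters,
\[
t_\cC-s_\cC=\alpha|\cC|/\vartheta+o(N^2),\qquad X^j_{t_\cC}-X^j_{s_\cC}=o(N).
\]
The same holds for selected negative clusters, with $X^-$ in place of $X^j$.
\item[(d)] $N^{-2}\big(T_\Lambda-\sum_{\cB\ \eta\text{-big}}(t_\cB-s_\cB)\big)$ is small as $\eta\to0$.
\end{enumerate}
\end{proposition}

We postpone the proof to \S\ref{subsec:expl} and derive the main theorem.

\subsection{Proof of Theorem~\ref{thm:main}}
Put $\Theta=(\alpha n/2)^{2/3}$. We first prove the convergence along our subsequence with $\Theta^{-1/2}$ in place of $\varepsilon_n$. Take $a_n=-h_n^0$ and $\delta_j=h_n^j-h_n^0$. Throughout this proof, times are divided by $\Theta$, and the processes $B,X^j,X^-$ by $\sqrt\Theta$.

The martingales $\int1^+dB$ and $-\int1^-dB$ are orthogonal, with brackets $A^+$ and $A^-$. By Knight's theorem \cite[Chapter~V, Theorems~1.9 and~1.10]{RY}, on an enlarged space they equal $W(A^+_t)$ and $W'(A_t^-)$ for independent Brownian motions $W,W'$. By the choice of $\Theta$,
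\begin{equation}\label{eq:XW}
X_t^j=W^{\ell_j}(A_t^+)+o(1),\qquad X_t^-=(W')^{-\ell_0}(A_t^-)+o(1),
\end{equation}
uniformly on bounded time intervals. Fix $\Lambda$ and $j$, write $X=X^j$, and consider the intervals $[s_\cC,t_\cC]$ of the selected $j$-clusters. The negative clusters are treated in the same way.

\smallskip\noindent\emph{Step 1: $\min_{[s_\cC,t_\cC]}X\ge X_{s_\cC}-o(1)$, uniformly in $\cC$.} Let $\tau$ be the first time lying in one of these intervals at which $X_\tau=X_{s_\cC}-\epsilon$. It is a stopping time. On the rest of that interval $A^+$ grows at unit speed, so
\[
X_{\tau+s}-X_\tau\le B_{\tau+s}-B_\tau+Cs-s^2/2 .
\]
With conditional probability at least $c(\epsilon)>0$, the right side stays below $\epsilon/2$ for all $s\ge0$. In that case either $t_\cC=\infty$ or $X_{t_\cC}-X_{s_\cC}\le-\epsilon/2$. By Proposition~\ref{prop:expl}(a,c), $c(\epsilon)\,\P_{a_n}[\tau<\infty]\to0$.

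\smallskip\noindent\emph{Step 2: $X_{s_\cC}\le\min_{[0,s_\cC]}X+o(1)$, uniformly in $\cC$.} Let $\iota_t$ be the indicator of $\bigcup_\cC(s_\cC+\epsilon,t_\cC]$, a predictable process. The interval of a positive block lies in that of the $j$-cluster containing it. By Proposition~\ref{prop:expl}(d) and the tightness of the number of big blocks,
\begin{equation}\label{eq:cover}
\int_0^{T_\Lambda}(1-\iota)\,dA^+\quad\text{is small as }\epsilon\to0 .
\end{equation}
The martingale part of $\int(1-\iota)\,dX$ has bracket $\int(1-\iota)\,dA^+$, and its drift has total variation at most $C+T_\Lambda$ times this bracket. So $\sup_{t\le T_\Lambda}|\int_0^t(1-\iota)\,dX|$ is small as $\epsilon\to0$.

For $s\le s_\cC$, the integral $\int_s^{s_\cC}\iota\,dX$ is a sum of at most $T_\Lambda/\epsilon$ terms $X_{t_{\cC'}}-X_{s''}$, with $s''\in[s_{\cC'},t_{\cC'}]$. Each term is at most $o(1)$, by Step 1 and Proposition~\ref{prop:expl}(c). Letting $n\to\infty$ and then $\epsilon\to0$ proves the claim.

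\smallskip\noindent\emph{Step 3: passage to the limit.} Map the intervals by $A^+$. This preserves their lengths and places them in $[0,S]$, where $S=A^+_{T_\Lambda}$. Sort them by length. Take a joint subsequential limit in law of these intervals for all $j$, of their negative counterparts, and of $(W,W',A^\pm_{T_\Lambda})$.

For each $j$ the limiting intervals have disjoint interiors, and their total length is $S$ by \eqref{eq:cover}. By Steps 1 and 2, Proposition~\ref{prop:expl}(c) and \eqref{eq:XW}, each limiting interval $[x,y]$ satisfies
\[
W^{\ell_j}(x)=W^{\ell_j}(y)=\min_{[0,y]}W^{\ell_j}.
\]
Almost surely, every such interval with $x<y$ is an excursion interval. This is a standard property of Brownian motion, and it carries over by local absolute continuity. So the nondegenerate limiting intervals are exactly the excursion intervals in $[0,S]$.

Since $\vartheta\Theta/\alpha=\beta_nn\Theta^{-1/2}$, Proposition~\ref{prop:expl}(c) identifies their lengths with the limits of the rescaled selected volumes. The convergence holds in $\ell^2$, by \eqref{eq:small} and \eqref{eq:tight} applied to $\psi-\delta_j$.

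Now let $\Lambda\to\infty$. By Proposition~\ref{prop:expl}(a,b), the larger of $A^\pm_{T_\Lambda}$ tends to infinity in probability. By \eqref{eq:XW}, the smaller of $X^0_{T_\Lambda}$ and $X^-_{T_\Lambda}$ then tends to $-\infty$. By (b) both do, and hence both $A^\pm_{T_\Lambda}$ tend to infinity. Together with \eqref{eq:unsel}, this proves the convergence along the subsequence.

\smallskip\noindent\emph{Step 4: the normalization.} For the full sequence define $\varepsilon_n>0$ by
\[
\E\exp\big(-V_1^{\ge0}/(\beta_nn\varepsilon_n)\big)=\E\exp(-\gamma_1(0)).
\]
The left side is continuous and strictly increasing in $\varepsilon_n$, with range $(0,1)$. Along any subsequence as above, the convergence at level $0$ forces $\varepsilon_n\sqrt\Theta\to1$. Every subsequence contains such a subsequence. Hence $\varepsilon_n\asymp n^{-1/3}$, and the convergence holds along the full sequence. \qed

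\subsection{Proof of Proposition~\ref{prop:expl}}\label{subsec:expl}
We first show that the big blocks make up most of the explored set. Put
\[
\Delta_\eta=\sum_{\text{selected sign clusters }\cC}(v+w)(\cC)-\sum_{\eta\text{-big blocks }\cB}(v+w)(\cB).
\]
Every vertex and every directed edge contributes a nonnegative amount to $\Delta_\eta$.

\begin{lemma}\label{lem:def}
Under each $\mu_A$, the variable $N^{-2}\Delta_\eta$ is small as $\eta\to0$.
\end{lemma}
\begin{proof}
Let $\theta''=(1+\theta)/\vartheta$. Given $\psi$, the mean of $\sum_{\cC\text{ selected}}\big|(v+w)(\cC)-\theta''|\cC|\big|$ is at most
\[
\Lambda N^{-2}\sum_\cC|\cC|\cdot\big|(v+w)(\cC)-\theta''|\cC|\big|=o_\mu(N^2),
\]
by Cauchy--Schwarz, \eqref{eq:tight} and Proposition~\ref{prop:vol}. That proposition also applies to the big blocks. So, up to $o_\mu(N^2)$, $\Delta_\eta$ is $\theta''$ times the number of selected vertices outside big blocks.

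Fix $\eta'\in(0,1)$. By \eqref{eq:small}, the expected number of selected $x$ with $\cp(\cC_x)\le\eta'N^2$ is at most $C\sqrt{\eta'}N^2$ for large $n$.

Consider the remaining vertices $x$, with $\eta$ much smaller than $\eta'$. Apply Propositions~\ref{prop:vol} and~\ref{prop:cap} to $\psi$ and to $\psi-\delta_J$. With probability tending to one, every such $x$ satisfies the following event $E_x$: we have $\cp(\cC_x)>\eta'N^2$ and $\psi_x>0$, and either $\psi_x\le\delta_J$ or the block of $x$ has capacity and mass at most $C\eta N^2$.

Explore from $z_1=x$, and let $\tau$ be the first positive resting time. If $0<\psi_x\le\delta_J$, then $\tau\le C$. If $\psi_x>\delta_J$, then $\tau$ is the capacity of the block of $x$. On $E_x$, therefore, $\tau\le C\eta N^2$, and \eqref{eq:Y} with $\delta=\delta_J$ gives $0\le Y_\tau\le C\tau/N$. By \eqref{eq:arm}, and by \eqref{eq:capmean} for $\psi-\delta_J$,
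\[
\mu_A(E_x)\le C(\eta')N^{-2}\,\E\big[\tau\wedge C\eta N^2;\ \psi_x>0\big]\le C(\eta')N^{-2}(1+\sqrt\eta N).
\]
Sum over $x$, and let $n\to\infty$, $\eta\to0$ and $\eta'\to0$ in this order.
\end{proof}

We prove Proposition~\ref{prop:expl} under the measures $\mu_A$, and then transfer it to $\P_{a_n}$.

\smallskip\noindent\emph{Proof of (a).} Given $\psi$, the mean of $\sum_{\cC\text{ selected}}v(\cC)$ is at most $\Lambda N^{-2}\sum|\cC|v(\cC)=O_\mu(N^2)$. So $T_\Lambda=O_\mu(N^2)$, by Lemma~\ref{lem:cap}(a,b).

Let $Z=N\pi(\psi1_{V\setminus K_{T_\Lambda}})$. By \eqref{eq:unsel}, Proposition~\ref{prop:vol} and \eqref{eq:rade}, $Z$ is small as $\Lambda\to\infty$. On the other hand, under $\mu$ and given $\cF_{T_\Lambda}$, the variable $Z$ has law $\mathcal N(0,N^2/T_\Lambda)$, and $N\pi(\psi)-Z$ is known. Comparing the events $|Z|\le\epsilon$ and $|Z|\le1$, we get for $\epsilon\le1$
\[
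N\mu\big(T_\Lambda\le\Gamma N^2,\ |Z|\le\epsilon,\ |N\pi(\psi)|\le A\big)\le C(\Gamma)\,\epsilon\,N\mu\big(|N\pi(\psi)|\le A+2\big)\le C(\Gamma,A)\,\epsilon .
\]
Hence $N^2/T_\Lambda$ is small as $\Lambda\to\infty$.

\smallskip\noindent\emph{Durations.} Write $\mathrm{Err}$ for quantities bounded by $C\Delta_\eta+o_\mu(N^2)$, uniformly over the times and clusters involved. Let $t\le T_\Lambda$ be a resting time. Each block is then finished or untouched. Let $\tilde r$ be the sum of $r(\cB)$ over the finished $\eta$-big blocks. Then $\tilde r\le r^t$, and by concavity of $\rho$ we have $q(r^t)-q(\tilde r)\le\Delta_\eta$.

Two distinct blocks lie in distinct sign clusters of $\psi$ or of $\psi-\delta_J$. By monotonicity of $I$ and Proposition~\ref{prop:cap}, their interaction is $o_\mu(N^2)$. Lemma~\ref{lem:cap}(a,b) and Proposition~\ref{prop:cap} now give the first of the relations
\begin{equation}\label{eq:book}
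t=\alpha\sum_\cB w(\cB)+\mathrm{Err},\qquad n\pi(\psi1_{K_t})=\sum_\cB\sigma_\cB w(\cB)+\mathrm{Err},
\end{equation}
where the sums run over the finished $\eta$-big blocks. The second follows from the definition of $\Delta_\eta$.

A single step changes $q$ by at most $1$. So all steps before $T_\Lambda$ have duration $o_\mu(N^2)$, uniformly. Apply \eqref{eq:book} at the resting times $s'_\cC$ and $t_\cC$, and use Proposition~\ref{prop:vol}. This gives $t_\cC-s_\cC=\alpha|\cC|/\vartheta+\mathrm{Err}$. Letting $\eta\to0$ and using Lemma~\ref{lem:def} proves the first part of (c).

In particular $t_\cB-s_\cB=\alpha w(\cB)+o_\mu(N^2)$ for big blocks. So \eqref{eq:book} at $t=T_\Lambda$ proves (d). The interval of a block consists of steps of its own sign. Letting $\eta\to0$ again, we obtain, uniformly over resting times $t\le T_\Lambda$,
\[
t=A_t^++A_t^-+o_\mu(N^2),\qquad \alpha n\,\pi(\psi1_{K_t})=A_t^+-A_t^-+o_\mu(N^2).
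\]
Multiplying these relations,
\begin{equation}\label{eq:bulk}
t\,\pi(\psi1_{K_t})=\frac{(A_t^+)^2-(A_t^-)^2}{\alpha n}+o_\mu(N).
\end{equation}

\smallskip\noindent\emph{Proof of (b).} The first assertion has just been shown. It says that the root steps have total duration $o_\mu(N^2)$, so they contribute $o_\mu(N)$ to $Y_{T_\Lambda}$. At time $T_\Lambda$ all tips have value zero. Thus \eqref{eq:Y} with $\delta=0$ and \eqref{eq:bulk} give the second assertion.

\smallskip\noindent\emph{Proof of the second part of (c).} Let $\cC$ be a selected $j$-cluster, and let $r$ be the state at time $s'_\cC$. Compare \eqref{eq:Y}, with $\delta=\delta_j$, at the times $s'_\cC$ and $t_\cC$. By Lemma~\ref{lem:order}, $\zeta_y-\delta_j\bar r_y$ is initially at most $\delta_j\bar r_y$ in absolute value, and it is unchanged at every $y$ that remains unrevealed. By Lemma~\ref{lem:cap}(d), the last sum in \eqref{eq:Y} therefore changes by at most
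\[
\delta_j\big(I(r,\cC)+o_\mu(N^2)\big).
\]
(If $r=0$, or if $\cC$ is a negative cluster and $\delta=0$, that sum vanishes at both times.)

By Lemma~\ref{lem:cap}(b), $I(r,\cC)\le\sum_\cB I(\cB,\cC)+C\Delta_\eta$, the sum running over big blocks finished by time $s'_\cC$. Each of these lies in a sign cluster of $\psi-\delta_j$ other than $\cC$, whose vector dominates $r(\cB)$. So $I(r,\cC)=o_\mu(N^2)$, by Proposition~\ref{prop:cap} and Lemma~\ref{lem:def}. The last sum in \eqref{eq:Y} thus changes by $o_\mu(N)$.

Also $t\delta_j\pi(1_{K_t})=O_\mu(1)$ for $t\le T_\Lambda$. By the Brownian modulus of continuity, replacing $s'_\cC$ by $s_\cC$ costs $o_\mu(N)$. Combining these facts with \eqref{eq:bulk}, we see that the increment of
\[
Y_t-\delta_jt-\frac{(A_t^+)^2-(A_t^-)^2}{\alpha n}
\]
over $[s_\cC,t_\cC]$ is $o_\mu(N)$. As $A^-$ is constant on this interval, this is the increment of $X^j$. For a negative cluster the same computation, with $\delta=0$, gives minus the increment of $X^-$.

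\smallskip\noindent\emph{Transfer to a fixed level.} The sum of $v$ over selected positive clusters is increasing in $\psi$, and the sum over selected negative clusters is decreasing. Compare them with their values for means in $[a_n,a_n+1/N]$ and in $[a_n-1/N,a_n]$, respectively. This shows that both sums are $O(N^2)$ in $\P_{a_n}$-probability. Hence so is $T_\Lambda$.

All quantities in the proposition are $\cF_{T_\Lambda}$-measurable. For $E\in\cF_t$, Lemma~\ref{lem:mg}(c) and Cauchy--Schwarz give $\P_a[E]^2\le e^{(a-a')^2t}\,\P_{a'}[E]$. Averaging over $a'$, we get for $E\in\cF_{T_\Lambda}$
\[
\P_{a_n}\big[E,\ T_\Lambda\le\Gamma N^2\big]^2\le C(\Gamma)\,\mu_1\big(E,\ T_\Lambda\le\Gamma N^2\big),
\]
with $C(\Gamma)$ independent of $\Lambda$. All the assertions therefore pass from $\mu_1$ to $\P_{a_n}$. \qed

\subsection{Proof of Proposition~\ref{prop:sharp}}\label{subsec:sharp}
Suppose that the conclusion of Theorem~\ref{thm:main} holds, and put $\Gamma=\log^2n$. The lower bound on $g(x,x)$ in Section~\ref{sec:prelim} uses only \eqref{D}, so $\beta_n\le C$. For fixed $\ell$, under $\P_{\ell\varepsilon_n}$, we then have $\sum_\cC|\cC|^2=O(N^4)$ and $\max_x|\psi_x|=O(\sqrt{\log n})$ in probability. Thus $\P_{\ell\varepsilon_n}[\Omega_\Gamma]\to1$. Integrating over $\ell\in[0,1]$ gives $\mu(\Omega_\Gamma)\ge c/N$.

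On $\Omega_\Gamma$, by \eqref{eq:signs} and the bound on $e_1$, the event
\[
|\pi(\psi)|\le2\sqrt\Gamma/N,\qquad|\langle\psi,e_1\rangle|\le C\sqrt{\Gamma N}
\]
has conditional probability at least $\frac12$ given $|\psi|$. Under every $\P_a$, the variable $\langle\psi,e_1\rangle$ is centered Gaussian with variance $1/\lambda_1$. Hence $\mu(\Omega_\Gamma)\le C\Gamma\sqrt{N\lambda_1}/N=o(1/N)$, a contradiction. \qed

\begin{thebibliography}{99}
\bibitem{AC} A.~Ab\"acherli and J.~\v{C}ern\'y, \emph{Level-set percolation of the Gaussian free field on regular graphs II: finite expanders}, arXiv:1909.01972.
\bibitem{AN} M.~Aizenman and C.~M.~Newman, \emph{Tree graph inequalities and critical behavior in percolation models}, J. Stat. Phys. 36 (1984).
\bibitem{Al} D.~Aldous, \emph{Brownian excursions, critical random graphs and the multiplicative coalescent}, Ann. Probab. 25 (1997), 812--854.
\bibitem{ALS} J.~Aru, T.~Lupu and A.~Sep\'ulveda, \emph{Excursion decomposition of the 2D continuum Gaussian free field}, preprint (2023).
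\bibitem{BBN} A.~Blanc-Renaudie, N.~Broutin and A.~Nachmias, \emph{The scaling limit of critical hypercube percolation}, arXiv:2401.16365.
\bibitem{BN} A.~Blanc-Renaudie and A.~Nachmias, \emph{Critical percolation on the discrete torus in high dimensions}, arXiv:2512.19672.
\bibitem{BM} N.~Broutin and J.-F.~Marckert, \emph{A new encoding of coalescent processes: applications to the additive and multiplicative cases}, Probab. Theory Related Fields 166 (2016); arXiv:1409.4266.
\bibitem{Ce} J.~\v{C}ern\'y, \emph{Giant component for the supercritical level-set percolation of the Gaussian free field on regular expander graphs}, arXiv:2105.13974.
\bibitem{CK} G.~Conchon-Kerjan, \emph{Anatomy of a Gaussian giant: supercritical level-sets of the free field on random regular graphs}, arXiv:2102.10975.
\bibitem{DW} J.~Ding and M.~Wirth, \emph{Percolation for level-sets of Gaussian free fields on metric graphs}, Ann. Probab. 48 (2020), 1411--1435.
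\bibitem{GP1} S.~Goswami and D.~Pal, \emph{Critical level-set percolation on finite graphs and spectral gap}, arXiv:2601.07802.
\bibitem{GP2} S.~Goswami and D.~Pal, \emph{Supercritical level-set percolation on finite graphs}, arXiv:2611.05299.
\bibitem{Lu} T.~Lupu, \emph{From loop clusters and random interlacements to the free field}, Ann. Probab. 44 (2016).
\bibitem{LW} T.~Lupu and W.~Werner, \emph{The random pseudo-metric on a graph defined via the zero-set of the Gaussian free field on its metric graph}, Probab. Theory Related Fields 171 (2018).
\bibitem{Ne} C.~M.~Newman, \emph{Normal fluctuations and the FKG inequalities}, Comm. Math. Phys. 74 (1980).
\bibitem{Pi} L.~D.~Pitt, \emph{Positively correlated normal variables are associated}, Ann. Probab. 10 (1982).
\bibitem{RY} D.~Revuz and M.~Yor, \emph{Continuous martingales and Brownian motion}, 3rd ed., Springer, 1999.
\end{thebibliography}
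\end{document}
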